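\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Infinitely many CMC tori]{Infinitely Many Tori of the Same Constant Mean Curvature in Closed Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spectral curves show that the round $3$-sphere contains infinitely many immersed tori of each constant mean curvature (CMC) $H$. We prove that for large $H$ this abundance requires neither integrability nor symmetry. If a closed oriented Riemannian three-manifold has infinite fundamental group, or has a hyperbolic closed geodesic, then for every sufficiently large $H$ it contains infinitely many geometrically distinct immersed tori of constant mean curvature $H$. On every such manifold, $S^3$ included, there is a $C^2$-open and dense set of metrics for which the number of these tori grows at least exponentially with the area.
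\end{abstract}

\maketitle

\section{Introduction}

Constant mean curvature (CMC) tori in three-dimensional space forms solve an integrable equation, and their construction reduces to periodicity conditions on a hyperelliptic spectral curve \cite{PS,Hi,Bo}. Carberry and Schmidt \cite{CS} proved that in the round $S^3$ these conditions hold on a dense set of spectral curves, for every spectral genus and every value $H$ of the mean curvature. Thus the round sphere contains infinitely many tori of any one mean curvature, and many complete non-compact surfaces lie in their closure.

Spectral curves are not available for a general metric, and one would like to know whether the abundance of tori disappears with them. Closed geodesics suggest that it should not. They exist in every non-trivial free homotopy class of every closed manifold, and for a generic metric their number grows exponentially with the length \cite{Co}. The purpose of this paper is to prove the corresponding statements for tori of one fixed, large mean curvature.

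Two kinds of existence results are known for general metrics. Min-max theory gives a closed CMC surface for every $H$, without control of the genus \cite{ZZ}. For almost every $H$ it gives a branched sphere in $S^3$ \cite{CZ}, and in general a branched surface whose genus is at most the Heegaard genus \cite{GL}. Perturbation methods do give tori. Mazzeo and Pacard \cite{MP2} constructed thin tubes about a non-degenerate closed geodesic, for radii avoiding a set of resonances, and Ma \cite{Ma} constructed tori of Delaunay type along such a geodesic. These are the results closest to ours; related constructions in manifolds with symmetry appear in \cite{BM,BP}. In \cite{MP2,Ma} the lower bound on $H$ depends on the geodesic, so these theorems do not supply infinitely many tori for any single $H$. We know of no earlier result which does so in a manifold without symmetry.

Our main result is Theorem~\ref{thm:main}. For an arbitrary metric on a closed oriented three-manifold there is a single constant $H_0$ with the following property. For every $H\ge H_0$, every non-trivial free homotopy class contains the core of a torus of constant mean curvature $H$. No non-degeneracy is assumed and no values of $H$ are excluded. Likewise, one constant serves for all closed geodesics in a given hyperbolic set. It follows that there are infinitely many tori of each large mean curvature for \emph{every} metric if the fundamental group is infinite, and for an open and dense set of metrics otherwise. We also obtain a counterpart of the density theorem of \cite{CS}: each geodesic in a hyperbolic basic set is followed by a CMC cylinder which is a limit of tori.

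The difficulty is that $H$ is fixed while the length of the torus tends to infinity. The inverse of the Jacobi operator is then unbounded, and small errors could make the neck size drift until the Delaunay approximation breaks down. We therefore solve the CMC equation on one Delaunay period only. The action of that solution is a generating function, and its sum over a closed chain of periods is a functional whose critical points are smooth tori (Lemma~\ref{lem:critical}). Delaunay surfaces are unstable, but if the periods are cut at the right place then the generating function is a multiple of the length plus a positive term, up to terms which do not affect the critical points (Lemma~\ref{lem:hessian}). We minimise over the positions of the necks and also over their number. A comparison involving only finitely many periods then rules out any drift (Lemmata~\ref{lem:straight} and \ref{lem:hyperbolic}). Requiring the number of necks to be odd ensures that we do not merely obtain coverings of finitely many tori.

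Minimising a sum of generating functions is the method of Aubry and Mather \cite{AL,Mat}. The idea of extending the generating function artificially and then confining the minimiser is due to Bernstein and Katok \cite{BK}. Matching CMC pieces along their boundaries is familiar from \cite{MP1}, and we use the flux formula of \cite{KKS}.

Section 2 sets up the generating function, and section 3 contains the theorem and its proof.

Our tori are Alexandrov immersed but in general not embedded, and we say nothing about small $H$. For large $H$ one case is left open, that of a manifold with finite fundamental group and no hyperbolic closed geodesic. The round sphere is of this kind, and there the conclusion holds by \cite{CS}. We expect it to hold for all such metrics, but we do not prove this.

\section{Generating Function Approach}

Throughout, $(M,g)$ is a closed connected oriented smooth Riemannian three-manifold with injectivity radius $\iota$. Mean curvature is the average of the principal curvatures, and $r=1/H$. A surface has mean curvature $H$ for $g$ exactly when it has mean curvature one for $r^{-2}g$. Such surfaces are the critical points of the \emph{action} $\mathrm{Area}-2\,\mathrm{Vol}$, which we always compute in $r^{-2}g$. The letters $c,C$ denote positive constants which never depend on $r$ or on the length of the tori under consideration.

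We begin with the Euclidean model. In cylindrical coordinates the action of a radial graph $R(z,\theta)$ is
\[
\iint\Bigl(\sqrt{R^2(1+R_z^2)+R_\theta^2}-R^2\Bigr)\,d\theta\,dz .
\]
For a rotational critical point $\rho(z)$, write $S=(1+\rho'^2)^{1/2}$. Then
\[
(\rho'/S)'=\frac1{\rho S}-2,\qquad\text{and}\qquad \tau=2\pi(\rho/S-\rho^2)\ \text{ is constant}.
\]
The weights $\tau\in(0,\pi/2)$ give Delaunay's unduloids. Their profiles lie in $(0,1)$ and oscillate about $1/2$. Their period $\ell$ is the perimeter of an ellipse with semi-axes $1/2$ and $\sqrt{\tau/2\pi}$, so $2<\ell<\pi$ and $d\ell/d\tau>0$. We normalise the profiles by
\[
\rho(0)=\tfrac12,\qquad \rho'(0)<0 .
\]
Fix any one weight $\tau$, and put $\kappa=\rho(0)\rho'(0)<0$ and $\eta=\rho'(0)/S(0)$. Since $\rho''/S^3=\tau/(2\pi\rho^2)-1$, the Gauss curvature is positive at $z=0$ and has exactly two zeros in $(0,\ell)$, both simple. We call the annulus between them the \emph{neck}.

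Let $X$ be a Killing field of $\R^3$, and span a cross-section of an annulus of mean curvature one by a disc. Let the conormal $\nu$ and the normal $\mathbf n$ of the disc point towards the upper end. The flux $\oint\langle X,\nu\rangle-2\int\langle X,\mathbf n\rangle$ does not depend on the cross-section \cite{KKS}. By the first variation formula, it is the rate of change of the action when the upper boundary and its disc are moved by $X$. For an unduloid whose axis passes through $o$ in the direction $v$, the flux is
\begin{equation}\label{eq:flux}
\tau\langle X(o),v\rangle .
\end{equation}
In particular, let $E(d)$ be the action of one period of the unduloid with period $d$. Then $E'(\ell)=\tau$ and $E''(\ell)=(d\ell/d\tau)^{-1}>0$.

An integration by parts shows that the second variation of the action on $0\le z\le\ell$ is
\begin{equation}\label{eq:second}
q(w)+\eta\oint\bigl(w(\ell,\theta)^2-w(0,\theta)^2\bigr)d\theta,\qquad
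q(w)=\iint\Bigl(\frac{\rho w_z^2}{S^3}+\frac{w_\theta^2-w^2}{\rho S}\Bigr)d\theta\,dz .
\end{equation}
The associated Jacobi operator has no kernel with zero boundary values. For non-zero Fourier modes in $\theta$ this is clear from the form of $q$. The rotational solutions are spanned by $\rho'$ and $\partial_\tau\rho$. Those vanishing at $0$ are the multiples of $\partial_\tau\rho$, and $\partial_\tau\rho(\ell)=-\rho'(0)\,d\ell/d\tau\ne0$.

We now transplant one period into $M$. Let $V^s$ be the Sobolev space of real functions on the circle whose Fourier coefficients of order $0$ and $\pm1$ vanish, with
\[
\|f\|_s^2=2\pi\sum_{|m|\ge2}|m|^{2s}|f_m|^2 ,\qquad \|f\|=\|f\|_{9/2}.
\]
An oriented orthonormal frame $F$ at $x\in M$ identifies $T_xM$ with $\R^3$. Together with a small $f\in V^{9/2}$ it determines the curve
\[
C(F,f):\ \theta\mapsto\exp_x\bigl(r(\tfrac12+f(\theta))(\cos\theta,\sin\theta,0)\bigr),
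\]
which bounds a disc in $\exp_x(e_3^\perp)$. Take $d$ near $\ell$ and $\Theta\in SO(3)$ near $1$. Transport $F$ parallelly a distance $rd$ along the geodesic in the direction $e_3$, and then rotate it by $\Theta$. This gives a frame $F'$ at a point $x'$. Choose a smooth function $\chi$ equal to $0$ near $0$ and to $1$ near $\ell$. Near the solid cylinder $y_1^2+y_2^2\le1$, $0\le y_3\le\ell$ define
\[
G(y)=r^{-1}\exp_x^{-1}\exp_{x'}\bigl(r(y-\ell e_3)\bigr),\qquad
\Psi(y)=\exp_x\bigl(ry+r\chi(y_3)(G(y)-y)\bigr).
\]
The metric $r^{-2}\Psi^*g$ depends smoothly on $(r,F,d,\Theta)$ up to $r=0$. At $r=0$ it is flat and independent of $F$, and it is the standard metric if moreover $d=\ell$ and $\Theta=1$.

The frame bundle is compact, so the implicit function theorem provides $\delta>0$ with the following property. Suppose that $r$, $|d-\ell|$, $\|f\|$, $\|f'\|$ and the angle of $\Theta$ are at most $\delta$. Then $C(F,f)$ and $C(F',f')$ bound an annulus of mean curvature $H$, which is the image under $\Psi$ of the radial graph of $\rho+w$. Here $w$ is $O(\delta)$ in $W^{5,2}\subset C^3$, and it is the only solution in a fixed $C^{2,1/2}$-neighbourhood of zero. We call this annulus a \emph{link}, and write $\cA(r,F,d,\Theta,f,f')$ for its action, the volume being that enclosed by the link and the two discs. It has three properties.
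\begin{enumerate}
\item $\cA$ is smooth up to $r=0$. Its $L^2$-gradients $\partial_f\cA$ and $\partial_{f'}\cA$ are smooth maps into $V^{7/2}$, being projections of the boundary values of a smooth function of $w$ and its first derivatives. These maps and $\cA$ have uniformly bounded derivatives up to order three.
\item By uniqueness, the link depends only on the two curves and discs. It is unchanged if a frame is rotated about its third vector and the boundary function is rotated accordingly.
\item By uniqueness and the compactness of $W^{5,2}\subset C^{2,1/2}$, the action is continuous when $f$ and $f'$ are given the weak topology.
\end{enumerate}
We shall decrease $\delta$ finitely many times, which does not affect the bounds in (1). The normalised generating function is
\[
U=\cA-E(\ell)-\tau(d-\ell)-\frac\eta2\bigl(\|f'\|_0^2-\|f\|_0^2\bigr).
\]

\begin{definition}
A \emph{chain} is a cyclic sequence of $n$ points $x_j\in M$ and functions $f_j$, subject to the following conditions. The numbers $d_j=\dist(x_j,x_{j+1})/r$ lie in $[1,4]$. If $v_j$ is the unit vector at $x_j$ pointing to $x_{j+1}$, then $f_j\in V^{9/2}$ is a function on the unit circle of $v_j^\perp$ with $\|f_j\|\le\delta$. The geodesic polygon with vertices $x_j$ is the \emph{core} of the chain.
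\end{definition}

Let $\beta_j$ be the angle between $v_{j+1}$ and the parallel transport of $v_j$, and put $\zeta_j=(d_j-\ell,\beta_j)$. The index $j$ is \emph{good} if $|\zeta_j|\le\delta$. In that case frames with third vectors $v_j$ and $v_{j+1}$ define a link, with action $\cA_j$ and normalised action $U_j$. If every index is good, the links form a piecewise smooth torus which bounds an immersed solid torus around the core. The last term of $U$ telescopes, so the action of this torus is
\begin{equation}\label{eq:F}
\sum_j\cA_j=\cF+n\bigl(E(\ell)-\tau\ell\bigr),\qquad\text{where}\quad \cF=\sum_j(\tau d_j+U_j).
\end{equation}
If this torus is smooth we call it a \emph{Delaunay torus} with $n$ necks. It has constant mean curvature $H$ and area at most $Cnr^2$ with respect to $g$. We often regard a chain as a periodic sequence indexed by $\Z$.

\section{Constant mean curvature tori in closed three-manifolds}

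Write $L(\fc)$ for the least length of a loop in the free homotopy class $\fc$. A \emph{hyperbolic set} is a compact invariant subset of the unit tangent bundle on which the geodesic flow is uniformly hyperbolic. The orbit of a hyperbolic closed geodesic is an example. A \emph{basic set} is a transitive, locally maximal hyperbolic set with dense closed orbits, and it is \emph{non-trivial} if it is not a single closed orbit.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed oriented Riemannian three-manifold.
\begin{enumerate}
\item[(a)] There are $H_0$ and $C$ such that for every $H\ge H_0$, every non-trivial free homotopy class $\fc$ contains the core of a Delaunay torus of mean curvature $H$. The core has length at most $(1+C/H)L(\fc)$.
\item[(b)] Suppose that $\pi_1(M)$ is infinite, or that $g$ has a hyperbolic closed geodesic. Then for every sufficiently large $H$ there are infinitely many immersed tori of constant mean curvature $H$ with pairwise distinct images.
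\item[(c)] For each $g$ in a $C^2$-open and dense set of smooth metrics on $M$ there is $c>0$ with the following property. For every sufficiently large $H$ and all sufficiently large $A$, there are at least $e^{cHA}$ such tori of area at most $A$.
\item[(d)] Let $\Lambda$ be a basic set. For every sufficiently large $H$, each geodesic in $\Lambda$ is followed at distance at most $C/H$ by a complete immersed cylinder of constant mean curvature $H$, which is a smooth local limit of tori of the same mean curvature.
\end{enumerate}
\end{theorem}

\begin{proof}
We shall establish three statements, each for all sufficiently small $r$.
\begin{enumerate}
\item[(I)] Part (a) holds, and the torus can be chosen with an odd number of necks (Lemmata~\ref{lem:straight} and \ref{lem:minimiser}).
\item[(II)] Let $\Lambda$ be a hyperbolic set. For every closed geodesic $\gamma$ in $\Lambda$, prime or iterated and of any length $T$, there is a Delaunay torus with an odd number $n$ of necks such that
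\[
\dist(x_j,\gamma(t_j))\le Cr,\qquad r\le t_{j+1}-t_j\le4r,\qquad t_{j+n}=t_j+T
\]
for suitable $t_j$. The bound on $r$ and the constant $C$ depend on $\Lambda$ but not on $\gamma$ (Lemmata~\ref{lem:inverse} and \ref{lem:hyperbolic}).
\item[(III)] If two Delaunay tori have the same image then, after shifting and possibly reversing one index, their vertices satisfy $\dist(x_j,\tilde x_j)\le Cr$ for all $j\in\Z$ (Lemma~\ref{lem:image}).
\end{enumerate}

Suppose that $\pi_1(M)$ is infinite. By geometrisation and Agol's theorem, $M$ has a finite cover with positive first Betti number \cite{Ag,AFW}. Take a loop in this cover along which some closed one-form has non-zero integral, and let $\fc$ be the class of its projection. Homotopies lift to the cover, so the stable length $\lim_{k\to\infty}L(\fc^k)/k$ is positive. Apply (I) to the classes $\fc^{2^k}$. Suppose that the tori for $k$ and $\tilde k$, with $n$ and $\tilde n$ necks, have the same image. By (III), the $\tilde n$-fold iterate of the first core is freely homotopic to the $n$-fold iterate of the second or to its reverse. Comparing stable lengths gives $2^k\tilde n=2^{\tilde k}n$. Since $n$ and $\tilde n$ are odd, $k=\tilde k$. This proves the first case of (b).

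Next suppose that the tori given by (II) for $\gamma$ and $\tilde\gamma$ have the same image. We claim that
\begin{equation}\label{eq:same}
\gamma\text{ and }\tilde\gamma\text{ have the same image},\qquad T/n=\tilde T/\tilde n .
\end{equation}
After a shift and a possible reversal, (III) gives $\dist(\gamma(t_j),\tilde\gamma(\tilde t_j))\le Cr$ for all $j$. Geodesic segments with lengths between $\iota/100$ and $\iota/2$ whose endpoints are $O(r)$-close have $O(r)$-close tangent vectors. Hence the two orbits of the geodesic flow stay $O(r)$-close under the piecewise linear change of time $t_j\mapsto\tilde t_j$. The flow is expansive on the hyperbolic set $\Lambda\cup(-\Lambda)$ \cite{BW,FH}. That is, given $\epsilon>0$, orbits which stay close enough under a continuous change of time coincide, and corresponding points are at most $\epsilon$ apart along the orbit. Taking $\epsilon=\iota/10$, we find for small $r$ that the orbits coincide and that $\tilde t_j-t_j$ is bounded. Division by $j$ gives \eqref{eq:same}.

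Now apply (II) to the $2^k$-fold iterates of one hyperbolic closed geodesic. By \eqref{eq:same} and the same parity argument, the resulting tori have distinct images. This completes the proof of (b).

Contreras \cite[Theorem A]{Co} proved that, on any closed manifold of dimension at least two, the smooth metrics whose geodesic flow has a non-trivial basic set are $C^2$-open and dense. Such a set contains at least $e^{hT}$ prime closed orbits of period at most $T$, for some $h>0$ and all large $T$ \cite{Bw}. By (II) each gives a torus of area at most $CT/H$, and by \eqref{eq:same} at most two give the same image. This proves (c).

For (d), approximate the given orbit by closed orbits in $\Lambda$ and apply (II), choosing $x_0$ near a fixed point of the given geodesic. The links are uniformly bounded in $W^{5,2}$. A diagonal subsequence therefore converges link by link, and by elliptic regularity smoothly, to the required cylinder.
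\end{proof}

We first show that $U$ is positive. For $\beta\in\R^2$, let $\Theta_\beta$ be the rotation through the angle $|\beta|$ which tilts $e_3$ towards $\beta$. By property (2), every link can be described with $\Theta=\Theta_\beta$. Put
\[
e=|d-\ell|^2+|\beta|^2+\|f\|_{1/2}^2+\|f'\|_{1/2}^2 .
\]

\begin{lemma}\label{lem:hessian}
\begin{enumerate}
\item[(a)] At $r=0$, $\Theta=1$, $f=f'=0$ and any $d$, the derivatives of $U$ with respect to $\Theta$, $f$ and $f'$ vanish.
\item[(b)] If also $d=\ell$, then $U$ and its derivative with respect to $d$ vanish. The Hessian of $U$ in $(d,\beta,f,f')$ is
\[
E''(\ell)\dot d^{\,2}+\alpha|\dot\beta|^2+Q(\dot f,\dot f'),
\]
where $\alpha>0$ and $Q(f,f')$ is comparable to $\|f\|_{1/2}^2+\|f'\|_{1/2}^2$. The $L^2$-gradient of $\frac12Q(f_-,f)+\frac12Q(f,f_+)$ with respect to $f$ is $\mathsf af+\mathsf b(f_-+f_+)$, for real Fourier multipliers satisfying
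\begin{equation}\label{eq:ab}
c|m|\le\mathsf a_m\le C|m|,\qquad 2|\mathsf b_m|\le(1-c)\mathsf a_m .
\end{equation}
\item[(c)] If $\delta$ is small enough, every link satisfies
\begin{equation}\label{eq:coercive}
ce-Cr\le U\le Ce+Cr .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
At $r=0$ the function $U$ is invariant under rotation of all the data about $e_3$. The variable $d$ has Fourier order $0$, the variable $\beta$ has order $\pm1$, and $f,f'$ contain only higher orders. Moreover, a rotation of $F'$ about $e_3$ has no effect when $f'=0$. This proves (a), and shows that the Hessian splits into three blocks. For $\beta=0$ and $f=f'=0$ the link is an unduloid and $\cA=E(d)$, which gives the first block.

For the second block, rotate the upper circle through an angle $\beta$ by the flow of $X=(y_3-\ell)e_1-y_1e_3$. The outward normal of the unduloid is $S^{-1}(\cos\theta,\sin\theta,-\rho')$. So the first variation of the link is the Jacobi field whose normal component, multiplied by $S$, equals $0$ at $z=0$ and $\kappa\cos\theta$ at $z=\ell$. For the Killing field $(y_3-\kappa)e_1-y_1e_3$ the same quantity is $(z-\kappa+\rho\rho')\cos\theta$, with boundary values $0$ and $\ell\cos\theta$. Hence, to first order, the link is the unduloid rotated through the angle $\beta\kappa/\ell$ about the point $\kappa e_3$. The derivative $\partial_\beta\cA$ is the flux of $X$. By \eqref{eq:flux} it equals
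\[
\tau\bigl\langle(\kappa-\ell)e_1,\ e_3+\tfrac{\beta\kappa}{\ell}e_1\bigr\rangle+O(\beta^2).
\]
Therefore $\alpha=\tau\kappa(\kappa-\ell)/\ell$. This is positive because $\kappa<0$, which is the reason for our normalisation of $\rho$.

By \eqref{eq:second} and the definition of $U$, the third block is $Q(f,f')=q(w)$, where $w$ is the Jacobi field with boundary values $f,f'$. On modes $|m|\ge2$ the form $q$ is equivalent to the square of the $W^{1,2}$-norm. The trace theorem gives the stated comparison. The form $Q$ is diagonal in $m$ with real coefficients. Evaluating it on a single mode with $f'=\pm f$ gives $c|m|\le\mathsf a_m\pm2\mathsf b_m\le C|m|$, which implies \eqref{eq:ab}.

For (c) it suffices to treat $r=0$. By property (1), the Hessian at any admissible point differs from that in (b) by a symmetric operator
\[
\R^3\oplus V^{9/2}\oplus V^{9/2}\longrightarrow\R^3\oplus V^{7/2}\oplus V^{7/2}
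\]
of norm $O(\delta)$. By symmetry the same bound holds with the exponents $(9/2,7/2)$ replaced by $(-7/2,-9/2)$. By interpolation it holds for $(1/2,-1/2)$. Thus for small $\delta$ all these Hessians are uniformly positive and bounded for the norm defining $e$, and Taylor's formula gives \eqref{eq:coercive}.
\end{proof}

The curves along which we cut the torus have fewer degrees of freedom than arbitrary curves. The next lemma shows that they have enough.

\begin{lemma}\label{lem:critical}
Let $\delta$ and $r$ be small, independently of $n$. Suppose that a chain satisfies $|\zeta_j|<\delta$ and $\|f_j\|<\delta$ for all $j$, and is a critical point of $\cF$ among chains with $n$ vertices. Then it defines a Delaunay torus.
\end{lemma}

\begin{proof}
We work in the metric $r^{-2}g$. Let $C_j$ be the curve at $x_j$, and let $N_j$ be the normalised sum of the outward normals of the two links which meet there. The sum of their outward conormals is $\varphi_jN_j$ for some function $\varphi_j$. The links have mean curvature one, and the contributions of the discs cancel. So by \eqref{eq:F}, a variation which moves $C_j$ with velocity $X_j$ changes $\cF$ at the rate
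\[
\sum_j\oint_{C_j}\varphi_j\langle N_j,X_j\rangle .
\]
It suffices to show that the functions $(\langle N_j,X_j\rangle)_j$ are dense in $\bigoplus_jL^2(S^1)$.

Vary $x_j$ and $f_j$, choosing frames which do not spin about $v_j$ to first order. Let $\omega\in v_j^\perp$ be a unit vector and let $P$ denote parallel transport. Up to errors which are $O(\delta+r)$ relative to the variation,
\begin{gather*}
X_j=\dot x_j+\dot f_j\,\omega-\tfrac12\langle\dot v_j,\omega\rangle v_j,\qquad
\dot v_j=(P\dot x_{j+1}-\dot x_j)^\perp/\ell,\\
S(0)N_j=\omega-\rho'(0)v_j .
\end{gather*}
With $k=-\kappa/\ell>0$ this gives
\begin{align*}
S(0)\langle N_j,X_j\rangle={}&\dot f_j-\rho'(0)\langle\dot x_j,v_j\rangle+\bigl\langle(1+k)\dot x_j^\perp-kP_j\dot x_{j+1}^\perp,\ \omega\bigr\rangle\\
&+O(\delta+r)\bigl(|\dot x_j|+|\dot x_{j+1}|+|\dot f_j(\omega)|\bigr),
\end{align*}
where $P_j:v_{j+1}^\perp\to v_j^\perp$ is an isometry. The three main terms occupy the Fourier modes $|m|\ge2$, $m=0$ and $|m|=1$ respectively. Since $\rho'(0)\ne0$ and $1+k>k>0$, they define an isomorphism
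\[
\bigoplus_j\bigl(T_{x_j}M\oplus V^0\bigr)\longrightarrow\bigoplus_jL^2(S^1)
\]
whose inverse is bounded independently of $n$. For small $\delta+r$ the full map is therefore an isomorphism too. As $V^{9/2}$ is dense in $V^0$, all $\varphi_j$ vanish. The torus is then locally a $C^{1,1}$ graph solving the mean curvature equation, so it is smooth.
\end{proof}

We turn to (I). If the index $j$ is not good, define $U_j$ to be a fixed constant larger than all values of $U$. Then $\cF$ is defined on every chain. Put
\[
e_j=|\zeta_j|^2+\|f_j\|_{1/2}^2+\|f_{j+1}\|_{1/2}^2 .
\]
For an index which is not good we have $\delta^2\le e_j\le C$. So \eqref{eq:coercive} holds for every $U_j$, with constants which now depend on $\delta$.

Give the $f_j$ the weak topology. The chains with $n$ vertices and core in a given class $\fc$ form a compact set, on which $\cF$ is lower semicontinuous by property (3). Also $\cF\ge(\tau-Cr)n$. Hence for small $r$ the functional $\cF$ attains its minimum among all chains with core in a non-trivial class $\fc$ and \emph{any odd number} of vertices. We call such a chain a \emph{minimiser}. Its core has length at least $2\iota$, so $n\ge\iota/2r$.

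\begin{lemma}\label{lem:straight}
As $r\to0$, the quantity $\max_je_j$ tends to zero uniformly over all minimisers in all non-trivial classes.
\end{lemma}

\begin{proof}
Fix an integer $K$, and consider indices $i<k$ with $k-i\le K$. For small $r$, the modifications below take place in a convex ball and preserve the homotopy class. Put $D=\dist(x_i,x_k)/r$.

Suppose first that $D\ge20$. Choose $N\equiv k-i\pmod2$ with $|N-D/\ell|\le1$. Replace the part of the chain between $x_i$ and $x_k$ by the geodesic segment joining them, divided into $N$ equal parts. Set $f=0$ at $x_i$ and at the new vertices. The result is again a chain with an odd number of vertices, and $N(D/N-\ell)^2\le C/D$. Let $u$ and $u'$ be the directions of the segment at $x_i$ and $x_k$. Minimality and \eqref{eq:coercive} give
\begin{multline}\label{eq:surgery}
\sum_{j=i}^{k-1}e_j+\Bigl(\sum_{j=i}^{k-1}d_j-D\Bigr)\\
\le C\bigl(e_{i-1}+e_k+|u-v_i|^2+|u'-v_k|^2+D^{-1}+Kr\bigr).
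\end{multline}
If $D<20$, we can instead join $x_i$ to $x_k$ by $20$ or $21$ steps of admissible length, going forwards and then backwards along a geodesic. In either case the left side of \eqref{eq:surgery} is at most a constant $C_1$, independent of $K$, once $r$ is small in terms of $K$.

If the lemma fails, there are minimisers with $r\to0$ and $e_0\ge\epsilon>0$. In normal coordinates at $x_0$, rescaled by $r^{-1}$, a subsequence converges to a chain in $\R^3$ indexed by $\Z$. The $f_j$ converge in $V^{1/2}$, so the $e_j$ converge. In the limit the left side of \eqref{eq:surgery} is at most $C_1$ for all $i<k$. In particular $\sum_{j\in\Z}e_j<\infty$, and $D\to\infty$ as $k-i\to\infty$. Moreover \eqref{eq:surgery} holds without the term $Kr$ whenever $D>20$.

Take $i=-k$, and let $u_k$ be the direction of $x_k-x_{-k}$. Then
\[
\frac12\sum_{j=-k}^{k-1}d_j|v_j-u_k|^2=\sum_{j=-k}^{k-1}d_j-D\le C_1 .
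\]
Along a subsequence $u_k\to u_\infty$, and so $\sum_{j\in\Z}|v_j-u_\infty|^2\le2C_1$. Thus $v_{\pm k}\to u_\infty$, and the right side of \eqref{eq:surgery} tends to zero along the subsequence. Hence $e_0=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:minimiser}
Let $\delta$ be small. For all sufficiently small $r$, every minimiser defines a Delaunay torus, and its core has length at most $(1+Cr)L(\fc)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:straight}, $\max_j|\zeta_j|\to0$ as $r\to0$. We must show that the constraints $\|f_j\|\le\delta$ are not active. Put $\Phi=\max_j\|f_j\|$. By property (1) and Lemma~\ref{lem:hessian}(b),
\[
\partial_{f_j}\cF=\mathsf af_j+\mathsf b(f_{j-1}+f_{j+1})+\varepsilon_j,\qquad
\|\varepsilon_j\|_{7/2}\le C\bigl(\Phi^2+\max_i|\zeta_i|+r\bigr).
\]
Here $C$ does not depend on $\delta$, and neighbouring circles are identified by rotations. Since $f_j$ minimises $\cF$ on a ball in $V^{9/2}$, there is $\mu_j\ge0$ such that the $m$-th Fourier coefficient of $\partial_{f_j}\cF$ is $-\mu_j|m|^9f_{j,m}$. Thus
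\[
\bigl(\mathsf a_m+\mu_j|m|^9\bigr)f_{j,m}=-\mathsf b_m(f_{j-1,m}+f_{j+1,m})-\varepsilon_{j,m}.
\]
By \eqref{eq:ab}, $\|f_j\|\le(1-c)\Phi+C\|\varepsilon_j\|_{7/2}$. Taking the maximum over $j$ gives $\Phi\le C\Phi^2+o(1)$. We fix $\delta$ so small that $C\delta\le1/2$, and conclude that $\Phi\to0$ as $r\to0$. The minimiser is therefore an interior critical point, and Lemma~\ref{lem:critical} applies.

Finally, divide a shortest closed geodesic in $\fc$ into $N$ equal parts, with $N$ odd and $|N-L(\fc)/r\ell|\le1$, and take all $f_j=0$. By \eqref{eq:coercive} and $L(\fc)\ge2\iota$, this chain has $\cF\le(\tau+Cr)L(\fc)/r$. The minimiser has $\cF\ge(\tau-Cr)\sum_jd_j$, which gives the length bound.
\end{proof}

This proves (I). A hyperbolic geodesic need not minimise length, so for (II) we first eliminate the transverse variables and then minimise over the remaining ones. From now on constants may depend on $\Lambda$.

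Let $\gamma$ be a unit speed closed geodesic in $\Lambda$ of length $T$. Trivialise its normal bundle over $\R$ by parallel transport, and write the Jacobi equation as $\xi''+\mathsf R(t)\xi=0$. For a small constant $\delta_1$, a \emph{subdivision} is a sequence $\mathbf t=(t_j)$ with
\[
t_{j+n}=t_j+T,\qquad n\text{ odd},\qquad \sigma_j:=(t_{j+1}-t_j)/r\in[\ell-\delta_1,\ell+\delta_1].
\]
Let $Y=(\xi_j,f_j)$ be a sequence in $\R^2\times V^{9/2}$ which is $n$-periodic up to the holonomy of $\gamma$. Put
\[
p_j=(\xi_{j+1}-\xi_j)/r,\qquad \|Y\|=\max_j\bigl(|\xi_j|+|p_j|+\|f_j\|\bigr).
\]
For small $\|Y\|$ these data define a chain with vertices $x_j=\exp_{\gamma(t_j)}\xi_j$ and only good indices. As frame at $x_j$ we take the parallel frame of $\gamma$, transported radially to $x_j$ and followed by the shortest rotation carrying its third vector to $v_j$.

The term $\tau d_j+U_j$ is then one fixed smooth function of $r$, of the frame at $\gamma(t_j)$, of $\sigma_j,\sigma_{j+1}$, and of
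\[
\xi_j,\quad p_j,\quad p_{j+1},\quad f_j,\quad f_{j+1}.
\]
It extends smoothly to $r=0$, where the expansion of the metric in Fermi coordinates gives
\[
d_j=\sigma_j+\frac{|p_j|^2}{2\sigma_j}-\frac{\sigma_j}2\langle\mathsf R(t_j)\xi_j,\xi_j\rangle+O\bigl((|\xi_j|+|p_j|)^3\bigr).
\]
By Lemma~\ref{lem:hessian}(a), the first derivatives of this function in the five displayed variables vanish at $r=0$, $Y=0$. If also $\sigma_j=\sigma_{j+1}=\ell$, then to first order the rotation is $\Theta_\beta$ with $\beta=(p_{j+1}-p_j)/\ell$. The Hessian in those variables is then
\begin{equation}\label{eq:model}
\frac\tau\ell|p_j|^2-\tau\ell\langle\mathsf R(t_j)\xi_j,\xi_j\rangle+\frac\alpha{\ell^2}|p_{j+1}-p_j|^2+Q(f_j,f_{j+1}).
\end{equation}

We measure a linear form $h$ in $\dot Y$ by the infimum of $\max_j(|h^1_j|+|h^2_j|+\|h^3_j\|_{7/2})$ over all representations
\[
h(\dot Y)=\sum_j\bigl(\langle h^1_j,\dot\xi_j\rangle+\langle h^2_j,\dot p_j\rangle+\langle h^3_j,\dot f_j\rangle_{L^2}\bigr).
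\]
In these norms the map $Y\mapsto d_Y\cF(\mathbf t,Y)$ has uniformly bounded first and second derivatives, and its value at $0$ is $O(r)$. Its derivative at $0$ is within $O(r+\delta_1)$ of the operator $\cL$ associated with the sum of the quadratic forms \eqref{eq:model}.

\begin{lemma}\label{lem:inverse}
For small $r$ and $\delta_1$ the operator $\cL$ is invertible, and its inverse is bounded independently of $r$, $\gamma$ and $\mathbf t$.
\end{lemma}

\begin{proof}
The equation $\cL Y=h$ decouples. Its $f$-part is $\mathsf af_j+\mathsf b(f_{j-1}+f_{j+1})=h^3_j$, which by \eqref{eq:ab} is solved by a Neumann series with the required bound. Its $\xi$-part is the finite-dimensional system
\begin{equation}\label{eq:jacobi}
\begin{gathered}
\frac{\Pi_j-\Pi_{j-1}}r=-\tau\ell\,\mathsf R(t_j)\xi_j-h^1_j,\\
\Pi_j=\frac\tau\ell p_j-\frac\alpha{\ell^2}(p_{j+1}-2p_j+p_{j-1})-h^2_j ,
\end{gathered}
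\end{equation}
so an a priori estimate suffices. If there is none, we find solutions with $r,\delta_1,h^1,h^2\to0$ for which $\max_j(|\xi_j|+|p_j|)=1$ is attained at $j=0$.

The first equation shows that $\Pi_j-\Pi_{j-1}=O(r)$. The operator applied to $p$ in the second equation commutes with the shift, and has a bounded inverse on bounded sequences by the maximum principle. Hence $p_j-p_{j-1}\to0$, and then $\Pi_j-\tau p_j/\ell\to0$, both uniformly in $j$.

Interpolate $\xi_j$ and $\Pi_j$ linearly as functions of $t-t_0$. These functions are uniformly bounded and uniformly Lipschitz. A subsequence converges locally uniformly to a solution of
\[
\xi'=\Pi/\tau,\qquad \Pi'=-\tau\,\mathsf R\,\xi
\]
along a geodesic in $\Lambda$, with $|\xi(0)|+\ell|\xi'(0)|=1$. This is a non-zero normal Jacobi field which is bounded on $\R$ together with its derivative. That contradicts hyperbolicity.
\end{proof}

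Fix such a $\delta_1$, small enough that the derivative of $d_Y\cF$ at $0$ is also uniformly invertible. By the inverse function theorem, for small $r$ and $\|h\|$ the equation $d_Y\cF(\mathbf t,Y)=h$ has a unique solution $Y(\mathbf t,h)$ in a ball of fixed radius. It is smooth in $(\mathbf t,h)$, and
\begin{equation}\label{eq:Y}
\|Y(\mathbf t,h)\|\le C(r+\|h\|),\qquad \|\partial_hY(\mathbf t,h)\|\le C .
\end{equation}
The reduced functional $\cK(\mathbf t)=\cF(\mathbf t,Y(\mathbf t,0))$ attains its minimum over all subdivisions, since only finitely many $n$ occur.

\begin{lemma}\label{lem:hyperbolic}
A subdivision minimising $\cK$ satisfies $|\sigma_j-\ell|\le Cr^{1/4}$ for all $j$. For small $r$ the chain $(\mathbf t,Y(\mathbf t,0))$ defines a Delaunay torus as in {\rm(II)}.
\end{lemma}

\begin{proof}
Put $K=\lceil r^{-1/2}\rceil$, which is much smaller than $n$, and fix $i$. Let $D=\sum_{j=i}^{i+K-1}\sigma_j$, and choose $N\equiv K\pmod2$ with $|N-D/\ell|\le1$. Dividing $[t_i,t_{i+K}]$ into $N$ equal parts gives a new subdivision $\mathbf t'$, since $|D/N-\ell|\le C/K$.

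Define $Y'$ to agree with $Y=Y(\mathbf t,0)$ at the old vertices. At the new ones, interpolate $\xi$ linearly and set $f=0$. Then $\|Y'\|\le Cr$ by \eqref{eq:Y}. For either chain,
\[
\tau d_j+U_j=\tau\sigma_j+\bigl(E(\sigma_j)-E(\ell)-\tau(\sigma_j-\ell)\bigr)+O(r).
\]
Only $O(K)$ terms have changed, the sum of the $\sigma_j$ is the same, and $E''(\ell)>0$. Therefore
\begin{equation}\label{eq:compare}
\cF(\mathbf t',Y')-\cK(\mathbf t)\le-c\sum_{j=i}^{i+K-1}(\sigma_j-\ell)^2+\frac CK+CKr .
\end{equation}

It remains to compare $\cF(\mathbf t',Y')$ with $\cK(\mathbf t')$. The form $h=d_Y\cF(\mathbf t',Y')$ has norm $O(r)$, and $Y'=Y(\mathbf t',h)$ by uniqueness. Write $h$ in terms of the $\dot\xi_j$ and $\dot f_j$ alone. Its coefficients are then $h^1_j-(h^2_j-h^2_{j-1})/r$ and $h^3_j$, which are $O(1)$. They vanish for all but $O(K)$ indices, because elsewhere they involve only unchanged links and $Y$ is critical. Hence $|h(\dot Y)|\le CK\|\dot Y\|$. By \eqref{eq:Y},
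\[
|\cF(\mathbf t',Y')-\cK(\mathbf t')|=\Bigl|\int_0^1s\,h\bigl(\partial_sY(\mathbf t',sh)\bigr)\,ds\Bigr|\le CKr .
\]
Since $\cK(\mathbf t')\ge\cK(\mathbf t)$, inequality \eqref{eq:compare} now gives $(\sigma_i-\ell)^2\le Cr^{1/2}$.

For small $r$ the minimum is thus interior, so $\cF$ is critical with respect to $\mathbf t$ as well as $Y$. The pairs $(t_j,\xi_j)$ are local coordinates for $x_j$, and so Lemma~\ref{lem:critical} applies. Finally $\dist(x_j,\gamma(t_j))=|\xi_j|\le Cr$ by \eqref{eq:Y}.
\end{proof}

\begin{lemma}\label{lem:image}
For small $\delta$ and $r$, statement {\rm(III)} holds.
\end{lemma}

\begin{proof}
Lift both immersions to the universal covers of the tori. By Baire's theorem their images share an open piece of surface, on which the mean curvature vector fixes the normal. Consider the set of pairs of points at which the two lifted immersions define the same germ of surface. Both immersions are graphs over tangent discs of uniform radius. Two such graphs of mean curvature $H$ which agree on an open set agree everywhere, by unique continuation. So a component of our set is a covering space of each plane. It is therefore the graph of an isometry between the planes which commutes with the immersions.

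Each link is $O(\delta)$-close in $C^3$ to one period of the unduloid. Hence the set where the Gauss curvature is negative consists of one neck in each link. In the universal cover these necks lift to strips indexed by $j\in\Z$. Two strips are consecutive exactly when they border the same component of the set of positive curvature. The isometry therefore acts on the indices by $j\mapsto\pm j+j_0$. The image of the $j$-th strip lies within $Cr$ of $x_j$, and (III) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-Manifold Groups}, European Mathematical Society, 2015.

\bibitem{AL} S. Aubry and P. Y. Le Daeron, \emph{The discrete Frenkel--Kontorova model and its extensions}, Physica D \textbf{8} (1983), 381--422.

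\bibitem{BK} D. Bernstein and A. Katok, \emph{Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian systems with convex Hamiltonians}, Invent. Math. \textbf{88} (1987), 225--241.

\bibitem{BP} R. G. Bettiol and P. Piccione, \emph{Delaunay-type hypersurfaces in cohomogeneity one manifolds}, Int. Math. Res. Not. (2016), 3124--3162.

\bibitem{Bo} A. I. Bobenko, \emph{All constant mean curvature tori in $\R^3$, $S^3$, $H^3$ in terms of theta-functions}, Math. Ann. \textbf{290} (1991), 209--245.

\bibitem{Bw} R. Bowen, \emph{Periodic orbits for hyperbolic flows}, Amer. J. Math. \textbf{94} (1972), 1--30.

\bibitem{BW} R. Bowen and P. Walters, \emph{Expansive one-parameter flows}, J. Differential Equations \textbf{12} (1972), 180--193.

\bibitem{BM} A. Butscher and R. Mazzeo, \emph{Constant mean curvature hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds}, arXiv:0812.3133.

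\bibitem{CS} E. Carberry and M. U. Schmidt, \emph{The closure of spectral data for constant mean curvature tori in $S^3$}, arXiv preprint, February 2012.

\bibitem{CZ} D. R. Cheng and X. Zhou, \emph{Existence of constant mean curvature 2-spheres in Riemannian 3-spheres}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem{Co} G. Contreras, \emph{Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. \textbf{172} (2010), 761--808.

\bibitem{FH} T. Fisher and B. Hasselblatt, \emph{Hyperbolic Flows}, European Mathematical Society, 2019.

\bibitem{GL} F. Gaia and X. Li, \emph{Existence of constant mean curvature surfaces with controlled topology in 3-manifolds}, arXiv:2602.16635.

\bibitem{Hi} N. J. Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. \textbf{31} (1990), 627--710.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. \textbf{30} (1989), 465--503.

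\bibitem{Ma} S. Ma, \emph{Constant mean curvature surfaces of Delaunay type along a closed geodesic}, arXiv:1412.4240.

\bibitem{Mat} J. N. Mather, \emph{Existence of quasi-periodic orbits for twist homeomorphisms of the annulus}, Topology \textbf{21} (1982), 457--467.

\bibitem{MP1} R. Mazzeo and F. Pacard, \emph{Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. \textbf{9} (2001), 169--237.

\bibitem{MP2} R. Mazzeo and F. Pacard, \emph{Foliations by constant mean curvature tubes}, Comm. Anal. Geom. \textbf{13} (2005), 633--670.

\bibitem{PS} U. Pinkall and I. Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.

\bibitem{ZZ} X. Zhou and J. J. Zhu, \emph{Min-max theory for constant mean curvature hypersurfaces}, Invent. Math. \textbf{218} (2019), 441--490.

\end{thebibliography}

\end{document}
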